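\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pdet}{pdet}
\DeclareMathOperator{\st}{st}

\title{Quadratic Hardness of Persistent Homology and\\ Laplacian Determinants via Trace Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear equations in combinatorial Laplacians of 2-complexes are as hard as general sparse linear equations, and Betti numbers are as hard as the rank of a sparse matrix. These reductions compare one problem of linear algebra with another and leave the true exponents open.

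We prove quadratic lower bounds from hypotheses that do not mention linear algebra. Unless the $k$-Cycle Hypothesis and the hypothesis on satisfiability of branching programs both fail, the persistence barcode of a 2-complex with $N$ simplices requires $N^{2-o(1)}$ time, over every field. The same bound holds for the first integer homology group and for the determinant of a sparse matrix. Already for graph Laplacians, it holds for the determinant, the spectrum and the effective resistances at high accuracy, and for one coordinate of the exact solution of one linear system.

We also give a matching algorithm. For every polynomially conditioned sparse matrix or combinatorial Laplacian, the determinant and any $N$ entries of the inverse (or their analogues for a singular Laplacian) can be found to high accuracy in $\Otil(N^2)$ bit operations. Under either hypothesis, the exponent of these two problems is therefore exactly $2$.
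\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Simplicial Complexes, Persistence, and Laplacian Determinants}

A filtration builds a simplicial complex by adding its $N$ simplices one at a time. Its \emph{persistence barcode} records when homology classes appear and disappear, and computing it is the basic task of topological data analysis. For graphs, union--find does this in nearly-linear time. From dimension two on, the standard algorithms are forms of Gaussian elimination. They take time $O(N^3)$ \cite{ELZ02}, or $O(N^\omega)$ with fast matrix multiplication \cite{MMS11}. A recent preprint gives $\omega\le 9/4$ over $\mathbb{C}$ \cite{OAI26}.

The combinatorial Laplacians $\calL_j=\partial_{j+1}\partial_{j+1}^\top+\partial_j^\top\partial_j$ carry the quantitative side of homology. Their determinants count spanning trees, which in higher dimensions are weighted by torsion \cite{Kal83,DKM09}. The entries of their pseudo-inverses give effective resistances. Linear equations in the graph Laplacian $\calL_0$ can be solved in nearly-linear time \cite{ST14}.

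Ding, Kyng, Probst Gutenberg and Zhang \cite{DKPZ22}, building on \cite{KZ17}, showed that solving in $\calL_1$ on 2-complexes is as hard as solving general sparse systems. They point to the optimal exponent for sparse systems as a major open problem. Earlier, Edelsbrunner and Parsa \cite{EP14} had shown that Betti numbers of 2-complexes are as hard as sparse rank. On the algorithmic side, Kelner \cite{Kel26} recently solved polynomially conditioned sparse systems in $\Otil(N^2)$ bit operations, improving on \cite{PV21,Nie22}.

Thus the known upper bounds lie at or somewhat above $N^2$, while the known reductions would be consistent with all of these problems taking nearly-linear time. We ask which of them really need quadratic time.

\subsection{Hardness Results Based on Cycle Detection and Satisfiability}

Each of our lower bounds follows from either one of two hypotheses. Both refer to randomized algorithms on a word RAM.

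\begin{hypothesis}[$k$-Cycle \cite{AHRVW19}; see also \cite{LVW18,DJVW22}]\label{hyp:cycle}
For every $\delta>0$ there is a $k$ such that no algorithm detects a cycle of length $k$ in a directed graph with $m$ edges in time $O(m^{2-\delta})$.
\end{hypothesis}

A (nondeterministic) \emph{branching program} is a directed acyclic multigraph with a start node and an accept node, whose arcs are labeled by literals. An assignment satisfies it if some path from start to accept has only true labels. Its size is the number of nodes plus arcs. The following is a version of the hypothesis proposed in \cite{AHVW16}.

\begin{hypothesis}[Branching program satisfiability]\label{hyp:bp}
There is no $\delta>0$ for which satisfiability of branching programs with $n$ variables and size $S$ can be decided in time $2^{(1-\delta)n}S^{O(1)}$.
\end{hypothesis}

A formula over $\{\wedge,\vee,\neg\}$ is a branching program of linear size. Refuting Hypothesis~\ref{hyp:bp} therefore means beating exhaustive search by an exponential factor on all formulas of subexponential size.

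The choice of hypothesis needs care. The 3SUM, APSP and Hyperclique Hypotheses were refuted this year \cite{AV26,Fis26}. Refutations of the Exponential Time Hypothesis, and hence of its strong form, have also been announced (see \cite{Fis26}). We use none of these, and we are not aware of an algorithm that refutes Hypothesis~\ref{hyp:cycle} or~\ref{hyp:bp}.

\subsection{Our Contributions}

\begin{theorem}[Informal First Main Theorem]
Under either hypothesis, the persistence barcode of a 2-complex with $N$ simplices requires time $N^{2-o(1)}$. So does its first integer homology group.
\end{theorem}

This separates 2-complexes from graphs without assuming that any linear-algebraic problem is hard. To our knowledge, it is the first quadratic lower bound of this kind for persistent homology. The exponent cannot be raised without proving $\omega>2$ under the same hypothesis.

\begin{theorem}[Informal Second Main Theorem]
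For polynomially conditioned sparse matrices and combinatorial Laplacians, the determinant and any $N$ entries of the inverse can be computed to high accuracy in $\Otil(N^2)$ bit operations. Under either hypothesis, both tasks require time $N^{2-o(1)}$, even for Laplacians of unweighted graphs.
\end{theorem}

The algorithm is unconditional. It obtains the determinant and the whole diagonal of the inverse at essentially the best known cost of a single solve. We know of no earlier quadratic bound for either task on general sparse matrices over the reals.

We also prove a lower bound for a single linear system. One potential difference in an electrical network takes time $N^{2-o(1)}$ to compute exactly, and the linear dependence of Laplacian solvers on $\log(1/\eps)$ is essentially optimal even when only this one number is wanted.

We do \emph{not} determine the exponent of solving one system to inverse-polynomial accuracy, nor that of computing one Betti number. Section~\ref{sec:overview} explains the obstacle for solving. Our results do restrict the possible algorithms: a subquadratic solver cannot come from a general routine for determinants or for exact solutions.

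\subsection{Related Works}

\paragraph{Hardness of Persistence.}
Lower bounds from sparse rank are known for Betti numbers \cite{EP14}, for persistence in $\mathbb{R}^3$ \cite{CPS22}, and for approximate Vietoris--Rips barcodes \cite{KM26}. Hardness of rank is also the assumption behind the lower bounds for linear equations in \cite{BV21}. Our disks are of the kind used in \cite{EP14,DKPZ22}. Our way of simulating deletions inside a filtration resembles the reduction from zigzag to ordinary persistence \cite{DH22}. Testing one source--sink pair at a time is the standard way to derive dynamic lower bounds from $k$-Cycle \cite{PVW20}.

\paragraph{Spectral Sums and Effective Resistances.}
Musco et al.\ \cite{MNSUW18} reduced triangle detection to accurate log-determinants and effective resistances by reading one term of a power series; see also \cite{DKS23}. Section~\ref{sec:lap} uses their idea. Triangles can be found in time $O(N^{3/2})$, so those reductions cannot give a quadratic bound. Spanning trees can be counted to constant accuracy in subquadratic time \cite{LY26}. Our bound shows that no such algorithm can depend only polylogarithmically on $1/\eps$.

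\paragraph{Computing Determinants.}
Over finite fields, Wiedemann's algorithm computes sparse determinants in $\Otil(N^2)$ operations \cite{Wie86}. Over the reals we combine three known ideas: Kelner's version of Dixon lifting \cite{Dix82,Kel26}, reading a determinant from the denominator of a solution after a random perturbation \cite{ABM99,EGV00}, and the outer product formula for the adjugate \cite{Sto15}. What we add is a small perturbation that makes them work together and keeps matrix--vector products fast.

\subsection{Organization of the Remaining Paper}

Section~\ref{sec:prelim} defines the intermediate problem from which all our reductions start. Section~\ref{sec:main} states the results formally and outlines the proofs. Sections~\ref{sec:hom}, \ref{sec:lap} and~\ref{sec:solve} prove the lower bounds, and Section~\ref{sec:alg} gives the algorithm. Appendix~\ref{app} derives the hardness of the intermediate problem from each hypothesis.

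\section{Preliminaries}\label{sec:prelim}

\subsection{Simplicial Homology}

We refer to \cite{EH10} for background. A \emph{filtration} is a sequence of complexes $\calK^1\subset\dots\subset\calK^N$, each obtained from the previous one by adding a simplex. For a field $\F$, its \emph{barcode} in degree one is the multiset of intervals characterized as follows. For all $i\le j$, the rank of $H_1(\calK^i;\F)\to H_1(\calK^j;\F)$ equals the number of intervals that contain $[i,j]$.

\subsection{Notation for Matrices and Vectors}

We write $A(i,j)$ for an entry, $e_v$ for a standard basis vector, and $\|A\|_{\max}$ for the largest absolute value of an entry. For a positive semidefinite $A$, $\pdet A$ is the product of its nonzero eigenvalues. The notation $\Otil$ hides factors polylogarithmic in $N$ and in the bit lengths involved. Algorithms may be randomized with error at most $1/3$, which we reduce by repetition as needed.

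Let $H$ be a connected graph with $\st(H)$ spanning trees, and let $\calL'$ be its Laplacian with the row and column of a vertex $o$ removed. The matrix-tree theorem gives $\st(H)=\det\calL'=\pdet(\calL_0)/|V(H)|$. The effective resistance between $v$ and $o$ is $(\calL')^{-1}(v,v)$. It is a linear combination of three entries of the pseudo-inverse $\calL_0^\dagger$.

\subsection{The Trace Detection Problem}

\begin{definition}[Trace Detection]
A \emph{layered graph} $G$ of depth $k$ is a directed graph without parallel edges, with layers $V_0,\dots,V_k$, in which every edge goes from some $V_i$ to $V_{i+1}$. The first layer consists of sources $s_1,\dots,s_r$ and the last of sinks $t_1,\dots,t_r$. The \emph{size} $N$ of $G$ is its number of vertices plus edges. Its \emph{path matrix} $M\in\Z^{r\times r}$ has $M(u,j)$ equal to the number of paths from $s_u$ to $t_j$. \emph{Trace Detection} asks whether $\tr M>0$.
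\end{definition}

\begin{lemma}\label{lem:start}
If Trace Detection can be solved in time $N^{2-\delta}k^{O(1)}$ for some $\delta>0$, then Hypotheses~\ref{hyp:cycle} and~\ref{hyp:bp} are both false.
\end{lemma}

The proof is in Appendix~\ref{app}. For Hypothesis~\ref{hyp:cycle} it is just color coding. Our reductions may therefore lose any factor $(k\log N)^{O(1)}$, since logarithms are absorbed by decreasing $\delta$.

\section{Main Results}\label{sec:main}

In the next three theorems, assume Hypothesis~\ref{hyp:cycle} or Hypothesis~\ref{hyp:bp}, and fix $\delta\in(0,1)$.

\begin{theorem}\label{thm:hom}
None of the following can be computed in time $O(N^{2-\delta})$:
\begin{enumerate}
\item[(a)] for any fixed field, the degree-one barcode of a filtered 2-complex with $N$ simplices;
\item[(b)] the order of $H_1(\calK;\Z)$ modulo $8$, for a 2-complex $\calK$ with $N$ simplices for which this group is finite;
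\item[(c)] the determinant modulo $8$ of an integer matrix with $N$ nonzero entries, all of absolute value at most $4$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lap}
Given a connected, simple, unweighted graph with $N$ edges and $\eps\in(0,1/2]$, none of the following can be computed in time $O(N^{2-\delta}\log^{O(1)}(1/\eps))$:
\begin{enumerate}
\item[(a)] the number of spanning trees, within a factor $1\pm\eps$;
\item[(b)] the effective resistances of all edges, each within $\pm\eps$;
\item[(c)] all eigenvalues of the Laplacian, each within $\pm\eps$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:solve}
Let $\calL_0$ be the Laplacian of a connected graph with $N$ edges and polynomially bounded positive integer weights. Given vertices $a,a',z,z'$, let $\phi$ solve $\calL_0\phi=e_z-e_{z'}$. The number $\phi(a)-\phi(a')$ cannot be computed exactly in time $O(N^{2-\delta})$, nor within $\pm\eps$ in time $\Otil(N\log^{1-\delta}(1/\eps))$.
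\end{theorem}

The remaining two statements are unconditional.

\begin{theorem}\label{thm:alg}
Let $A\in\Z^{n\times n}$ be nonsingular. Suppose we are given $\eps\in(0,1/2]$ and an integer $K\ge2$ with $\|A\|_{\max}\le K$ and $\|A^{-1}\|_2\le K$, and put $\tau=\log(nK/\eps)$. Suppose that multiplying $A$ or $A^\top$ by a vector of $O(\tau)$-bit integers takes $\Otil(N\tau)$ bit operations, where $N\ge n$.

Then in $\Otil(nN\tau)$ bit operations we can, with high probability, compute $\det A$ within a factor $1\pm\eps$ and build a data structure that returns any entry of $A^{-1}$ within $\pm\eps$ in $\Otil(n\tau)$ bit operations.
\end{theorem}

\begin{corollary}\label{cor:alg}
Suppose a complex has at most $N$ simplices of dimension $j$, and $\partial_j$ and $\partial_{j+1}$ have at most $N$ nonzero entries together. Given an integer $K\ge 1$ such that all nonzero eigenvalues of $\calL_j$ are at least $1/K$, we can compute $\pdet\calL_j$ within a factor $1\pm\eps$, and any $N$ entries of $\calL_j^\dagger$ within $\pm\eps$, in $\Otil(N^2\log(NK/\eps))$ bit operations with high probability.
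\end{corollary}

Graph Laplacians are polynomially conditioned. So Theorem~\ref{thm:lap}(a,b) shows that the exponent $2$ in Corollary~\ref{cor:alg}, and hence in Theorem~\ref{thm:alg}, is optimal.

\subsection{Overview of Our Proof}\label{sec:overview}

\paragraph{Encoding a Path Matrix.}
We take one loop for each vertex of $G$, and attach a disk that makes this loop homologous to the sum of the loops of its out-neighbors. The sinks then form a basis of $H_1$, and the class of $s_u$ is row $u$ of $M$. So a complex with $O(N)$ simplices holds the dense matrix $M$.

\paragraph{Reading the Diagonal.}
If we create the sources in order and kill the sinks in reverse order, the barcode gives the ranks of all leading submatrices of $M$. This is not enough, because the rank mixes $M(u,u)$ with earlier rows and columns. After row and column $u$ we therefore insert a unit row and a unit column that cancel them. Each diagonal entry is then tested alone, and one barcode answers all $r$ tests.

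\paragraph{Passing to Laplacians.}
Identifying $s_u$ with $t_u$ turns $\tr M$ into a count of shortest odd closed walks. Comparing a graph with its bipartite double cover removes all even walks from the log-determinant. Subdividing the edges makes the longer odd walks negligible.

\paragraph{The Algorithm.}
We perturb a multiple of $A$ to an integer matrix $B$ whose two largest leading minors are coprime. The denominator of one exact solution is then $\det B$. Modulo $\det B$ the adjugate has rank one, so one row and one column determine all of it.

\paragraph{Discussion.}
\begin{itemize}
\item \emph{Why is there no bound for one solve at inverse-polynomial accuracy?}\\
An approximate solution of a nonsingular system can be guessed and checked in nearly-linear time. A deterministic reduction from Hypothesis~\ref{hyp:bp} that gave any superlinear bound would thus yield certificates of \emph{un}satisfiability that can be checked in time $2^{(1-\delta)n}S^{O(1)}$. This is the obstacle identified in \cite{CGIMPS16}. It does not apply to barcodes or determinants, for which no such check is known.
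\end{itemize}

\section{Reducing Trace Detection to Homology of 2-Complexes}\label{sec:hom}

\subsection{Making the Trace Nonzero in a Field}

\begin{lemma}\label{lem:iso}
Fix a field $\F$. From a layered graph $G$ of depth $k\ge2$ we can sample, in time $O(N\log^2k)$, a layered graph of the same depth whose path matrix $M'$ satisfies the following. If $\tr M=0$, then $M'$ has zero diagonal. If $\tr M>0$, then $\tr M'\ne0$ in $\F$ with probability at least $1/8$.
\end{lemma}

\begin{proof}
Replace every vertex other than the sources and sinks by $c=\lceil\log_2k\rceil+1$ copies. For each edge $v\to w$, join each copy of $v$ to each copy of $w$ independently with probability $1/2$. Then, independently for each $u$, delete all edges leaving $s_u$ with probability $1/2$. Paths in the new graph project to paths in $G$, which gives the first claim.

Now let $s_u=v_0,\dots,v_k=t_u$ be a path of $G$, and consider the graph before the deletions. Let $z_i$ be the vector over $\F$ that counts the paths from $s_u$ to each copy of $v_i$, so $z_0=1$. Condition on all edges up to layer $i$, and suppose $z_i\neq0$. Each coordinate of $z_{i+1}$ is a nonzero linear form in its own fresh random bits. The coordinates therefore vanish independently, each with probability at most $1/2$.

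Hence $z_{k-1}\neq0$ with probability at least $1-k2^{-c}\ge1/2$, and $z_k\ne0$ with probability at least $1/4$. In that case, at most one of the two choices at $s_u$ in the deletion step gives trace zero.
\end{proof}

\subsection{Triangulating Loops and Disks}

\begin{lemma}\label{lem:pres}
Let $V$ be a nonempty finite set and $\calR$ a set of nonzero vectors in $\Z^V$. In time $O(|V|+\sum_{\rho\in\calR}\|\rho\|_1)$ we can build a 2-complex made of a loop for each $v\in V$ and a disk for each $\rho\in\calR$, with the following property.

Let $V'\subseteq V$, let $\calR'\subseteq\calR$ be supported on $V'$, and let $\Lambda$ be $\Z$ or a field. The union of the corresponding loops and disks has first homology $\Lambda^{V'}/\operatorname{span}\calR'$. Inclusions between such unions send $e_v$ to $e_v$.
\end{lemma}

\begin{proof}
Each loop consists of three edges through a common base vertex and two vertices of its own. For $\rho\in\calR$, take a closed walk $w_1,\dots,w_m$ that goes $|\rho(v)|$ times around the loop of each $v$, in the direction given by the sign of $\rho(v)$. Here $m=3\|\rho\|_1$. Add new vertices $c_1,\dots,c_m,o$ and, with indices modulo $m$, the triangles
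\[
\{w_i,w_{i+1},c_i\},\qquad\{w_{i+1},c_i,c_{i+1}\},\qquad\{c_i,c_{i+1},o\}.
\]
If the $w_i$ were distinct, these would triangulate a disk with boundary $w_1,\dots,w_m$. Every simplex off that boundary contains a new vertex. The only old neighbors of $c_i$ are $w_i$ and $w_{i+1}$, which are distinct. So repetitions among the $w_i$ identify no simplices off the boundary, and we have attached a 2-cell along the walk. The claim now follows from cellular homology.
\end{proof}

\subsection{Reduction Algorithm}

\noindent\textbf{Algorithm \textsc{ReduceToBarcode}}\\
\textbf{Input}: a layered graph $G$.\\
\textbf{Output}: a filtration, and complexes $\calK_u\subset\calK_u'$ in it for each $u\in[r]$.

\smallskip
We apply Lemma~\ref{lem:pres} with generators $V(G)\cup\{y_1,\dots,y_r\}$, writing $v$ for $e_v$. Each loop and each disk is added one simplex at a time, faces first.
\begin{enumerate}
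\item Add the loops $s_1,t_1,s_2,t_2,\dots,s_r,t_r$ in this order. Let $\calK_u$ be the complex just after the loop $s_u$.
\item Add the remaining loops. Add a disk for the relation $v-\sum_{v\to w}w$ for each $v\in V_1\cup\dots\cup V_{k-1}$, and a disk for $s_u-y_u-\sum_{s_u\to w}w$ for each $u$.
\item Add disks for the relations $y_r,t_r,y_{r-1},t_{r-1},\dots,y_1,t_1$ in this order. Let $\calK'_u$ be the complex just after the disk for $y_u$.
\end{enumerate}
The filtration has $O(N)$ simplices and is built in time $O(N)$.

\subsection{Relation Between the Barcode and the Diagonal}

\begin{lemma}\label{lem:rank}
The rank of $H_1(\calK_u;\F)\to H_1(\calK'_u;\F)$ is $2(u-1)$ if $M(u,u)=0$ in $\F$, and $2(u-1)+1$ otherwise.
\end{lemma}

\begin{proof}
Each relation in Step 2 eliminates one generator in favor of generators in the next layer and the $y_i$. Substitute from layer $k-1$ down to layer $0$. After Step 2, $H_1$ has basis $t_1,\dots,t_r,y_1,\dots,y_r$, and
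\[
s_i=y_i+\sum_{j=1}^r M(i,j)\,t_j .
\]
So $H_1(\calK'_u;\F)$ has basis $t_1,\dots,t_u,y_1,\dots,y_{u-1}$.

The image of $H_1(\calK_u;\F)$ is spanned by $t_1,\dots,t_{u-1}$ and $s_1,\dots,s_u$. Modulo $t_1,\dots,t_{u-1}$, we have $s_i=y_i+M(i,u)t_u$ for $i<u$, and $s_u=M(u,u)t_u$. The first $u-1$ of these vectors are independent, and no nonzero multiple of $t_u$ lies in their span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}(a)]
Apply Lemma~\ref{lem:iso} and then \textsc{ReduceToBarcode}, and compute the barcode. The index intervals from $\calK_u$ to $\calK'_u$ are nested and shrink as $u$ grows. So a binary search finds how many of them a given bar contains. Adding these counts over all bars gives the sum of the $r$ ranks in Lemma~\ref{lem:rank}.

This sum exceeds $r(r-1)$ exactly when some diagonal entry of $M'$ is nonzero in $\F$. A constant number of repetitions therefore solves Trace Detection, and Lemma~\ref{lem:start} applies.
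\end{proof}

\subsection{Integer Homology and Determinants}

\begin{proof}[Proof of Theorem~\ref{thm:hom}(b,c)]
By Lemma~\ref{lem:iso} with $\F=\F_2$, it suffices to find the parity of $\tr M$ for a given layered graph. Apply Lemma~\ref{lem:pres} with generators $V(G)$. Use the relation $v-\sum_{v\to w}w$ for every $v\notin V_k$, and the relation $t_u-4s_u$ for every $u$.

Eliminating generators as above shows that $H_1(\calK;\Z)$ is the quotient of $\Z^r$ by the rows of $I-4M$. Moreover,
\[
\det(I-4M)\equiv1-4\tr M\pmod{16}.
\]
So the group is finite, of order $|\det(I-4M)|$. This order is $\pm1$ modulo $8$ if $\tr M$ is even and $\pm3$ modulo $8$ if it is odd, which proves (b).

The relations form a square matrix with $O(N)$ nonzero entries of absolute value at most $4$. Its determinant is the order of the group up to sign, which proves (c).
\end{proof}

\section{Reducing Trace Detection to Laplacian Determinants and Resistances}\label{sec:lap}

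\subsection{Reduction Algorithm}

By appending layers that copy the sinks, we may assume that $k\ge3$ is odd and $N\ge4$. Put $h=\lceil k\log_2(2N)\rceil$.

\smallskip
\noindent\textbf{Algorithm \textsc{ReduceToLaplacian}}\\
\textbf{Input}: a layered graph $G$.\\
\textbf{Output}: two connected, simple, unweighted graphs $H_1,H_2$.
\begin{enumerate}
\item Identify $s_u$ with $t_u$ for each $u$ and forget directions. This gives a simple graph $G_1$. Let $A$ be its adjacency matrix.
\item Let $G_2$ be the bipartite double cover of $G_1$, with adjacency matrix $\left(\begin{smallmatrix}0&A\\A&0\end{smallmatrix}\right)$.
\item For $i=1,2$, obtain $H_i$ from $G_i$ by subdividing each edge with $h$ new vertices, and then adding a vertex $o$ adjacent to all others.
\end{enumerate}
Both graphs have $O(Nk\log N)$ edges.

\subsection{Relation Between Determinants and Odd Walks}

\begin{lemma}\label{lem:odd}
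$G_1$ has no closed walk of odd length less than $k$. It has a closed walk of length $k$ if and only if $\tr M>0$.
\end{lemma}

\begin{proof}
Each step changes the layer index by $\pm1$ modulo $k$. For a closed walk of odd length, the sum of these changes is odd and divisible by $k$. So the length is at least $k$. If it equals $k$, all steps go in the same direction, and the walk traces a path from some $s_u$ to $t_u$. Conversely, every such path closes up in $G_1$.
\end{proof}

Let $\calL'_i$ be the Laplacian of $H_i$ with the row and column of $o$ removed. The subdivision vertices of one edge span an $h\times h$ tridiagonal block $J$, with $3$ on the diagonal and $-1$ beside it. Its determinant $d_h$ satisfies $d_0=1$, $d_1=3$ and $d_h=3d_{h-1}-d_{h-2}$. Hence $2d_{h-1}\le d_h\le3d_{h-1}$. By Cramer's rule,
\[
\gamma:=J^{-1}(1,h)=1/d_h\in[3^{-h},2^{-h}],\qquad
\rho:=J^{-1}(1,1)=J^{-1}(h,h)=d_{h-1}/d_h\le1/2 .
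\]
Eliminating all these blocks from $\calL'_1$ and $\calL'_2$ leaves the Schur complements
\begin{equation}\label{eq:schur}
D-\gamma A\qquad\text{and}\qquad\begin{pmatrix}D&-\gamma A\\-\gamma A&D\end{pmatrix},
\end{equation}
where $D$ is diagonal with $D(v,v)=1+(1-\rho)\deg_{G_1}(v)$. Note that $\max\{1,\deg_{G_1}(v)/2\}\le D(v,v)\le N$. So $X=\gamma D^{-1}A$ is nonnegative, its row sums are at most $2\gamma\le 1/2$, and its nonzero entries are at least $\gamma/N$.

Let $R_1(v)$ be the effective resistance of the edge $vo$ in $H_1$. Let $R_2(v)$ be that of the edge from the first copy of $v$ to $o$ in $H_2$. Define
\[
\Phi=\ln\st(H_2)-2\ln\st(H_1),\qquad \Psi=\sum_{v\in V(G_1)}\big(R_1(v)-R_2(v)\big),\qquad\theta=\gamma^kN^{-k-1}.
\]

\begin{lemma}\label{lem:gap}
If $\tr M>0$, then $\Phi,\Psi\ge\theta$. Otherwise $\Phi,\Psi\le\theta/2$.
\end{lemma}

\begin{proof}
Splitting into symmetric and antisymmetric vectors turns the second matrix in \eqref{eq:schur} into $(D-\gamma A)\oplus(D+\gamma A)$. Also, $H_2$ has twice as many blocks $J$ as $H_1$, so the factors $d_h$ cancel in $\Phi$. Therefore
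\begin{align*}
\Phi&=\ln\det(I+X)-\ln\det(I-X)=2\sum_{j\text{ odd}}\frac{\tr X^j}{j},\\
\Psi&=\tfrac12\tr\big((D-\gamma A)^{-1}-(D+\gamma A)^{-1}\big)=\sum_{j\text{ odd}}\tr(X^jD^{-1}).
\end{align*}
All terms are nonnegative.

If $\tr M>0$, Lemma~\ref{lem:odd} gives $\tr X^k\ge k(\gamma/N)^k$. The term $j=k$ is then at least $\theta$ in both sums.

Otherwise all terms with $j\le k$ vanish. Since $\tr X^j\le N(2\gamma)^j$, both sums are at most $4N(2\gamma)^{k+2}$. Using $\gamma\le(2N)^{-k}$, we get
\[
4N(2\gamma)^{k+2}/\theta=4(2N)^{k+2}\gamma^2\le4(2N)^{2-k}\le1/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lap}]
By Lemma~\ref{lem:gap}, it suffices to find $\Phi$ or $\Psi$ with error less than $\theta/4$. Let $N'$ be the number of edges of $H_2$, and take $\eps=\theta/(100N')$. Then $\log(1/\eps)=O(k^2\log N)$.

An algorithm for (a) gives $\Phi$ and an algorithm for (b) gives $\Psi$, to the required accuracy. For (c), note that $H_i$ contains a spanning star, so its nonzero Laplacian eigenvalues are at least $1$. Their approximations give $\ln\st(H_i)$ within $2N'\eps$, and hence $\Phi$. In each case Trace Detection is solved in time $N^{2-\delta}(k\log N)^{O(1)}$, and Lemma~\ref{lem:start} applies.
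\end{proof}

For constant $k$ the accuracy used here is inverse-polynomial.

\section{Reducing Trace Detection to One Laplacian Linear System}\label{sec:solve}

\subsection{Reduction Algorithm}

\noindent\textbf{Algorithm \textsc{ReduceToSystem}}\\
\textbf{Input}: a layered graph $G$.\\
\textbf{Output}: a symmetric integer matrix $S$ and two indices $a,z$.
\begin{enumerate}
\item Replace the out-edges of each vertex by a binary tree, so that every edge becomes a path of length exactly $\lceil\log_2N\rceil$. All source--sink paths now have length $k'=k\lceil\log_2N\rceil$.
\item Put $c=k+1$. Add directed paths $a_0\to\dots\to a_{cr}$ and $z_0\to\dots\to z_{cr}$. For each $u\in[r]$, add the edges $a_{cu}\to s_u$ and $t_u\to z_{cu}$. Let $a=a_0$ and $z=z_{cr}$.
\item Let $A$ be the adjacency matrix of this acyclic graph and let $N'$ be its size. Put $R=4N'$, $T=RI-A$ and $S=T^\top T$.
\end{enumerate}
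Here $N\le N'=O(N(k+\log N))$, and all out-degrees are at most two. So $S=R^2I-R(A+A^\top)+A^\top A$ has $O(N')$ nonzero entries, each of magnitude $O(N'^2)$.

If $v$ has in-degree $d$, then $S(v,v)=R^2+d$, and the other entries in row $v$ have absolute sum at most $RN'+d$. Hence $S$ is strictly diagonally dominant.

\subsection{Relation Between the Solution and the Trace}

\begin{lemma}\label{lem:digit}
Any approximation of $R^{k'+cr+4}S^{-1}(a,z)$ within $\pm1/4$ determines $\tr M$.
\end{lemma}

\begin{proof}
No edge leaves $z$, so $T^\top e_z=Re_z$ and $S^{-1}(a,z)=T^{-1}(a,z)/R$. We have $T^{-1}=\sum_{m\ge0}A^m/R^{m+1}$. A path from $a$ to $z$ through $s_u$ and $t_j$ has length $k'+2+cr+c(u-j)$. Therefore
\[
R^{k'+cr+4}S^{-1}(a,z)=\sum_{u,j}M(u,j)\,R^{c(j-u)}.
\]
The entries of $M$ sum to at most $N^k<R^c/4$. So the terms with $j<u$ total less than $1/4$, while the terms with $j>u$ are multiples of $R^c$. Rounding the approximation to the nearest integer and reducing modulo $R^c$ gives $\tr M$.
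\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
We pass from $S$ to a graph by Gremban's construction \cite{Gre96}. Take vertices $v^+,v^-$ for each index $v$, and one more vertex $o$. For distinct $v,w$, add edges of weight $|S(v,w)|$ as follows: $v^+w^+$ and $v^-w^-$ if $S(v,w)<0$, and $v^+w^-$ and $v^-w^+$ if $S(v,w)>0$. Join both $v^+$ and $v^-$ to $o$ with the positive weight $S(v,v)-\sum_{w\ne v}|S(v,w)|$.

If $Sx=e_z$, then $\phi(v^\pm)=\pm x(v)$ and $\phi(o)=0$ solve $\calL_0\phi=e_{z^+}-e_{z^-}$. Hence $\phi(a^+)-\phi(a^-)=2S^{-1}(a,z)$. By Lemma~\ref{lem:digit}, $\Otil(Nk)$ bits of this number determine $\tr M$. Either of the two running times would therefore solve Trace Detection in time $N^{2-\delta}(k\log N)^{O(1)}$, and Lemma~\ref{lem:start} applies.
\end{proof}

\section{Computing Determinants and Inverse Entries in Quadratic Time}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. We may assume $n\ge2$.

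\subsection{The Perturbed Matrix}

Put
\[
Y=nK\lceil1/\eps\rceil\ge8,\qquad W=Y^{10},\qquad Q=210\,Y^{12}.
\]
Let $E_1(i,j)=\xi_{i-j}$ be a random Toeplitz matrix. Let $E_2$ have random entries in the positions with $|i-j|=1$ and zeros elsewhere. All these random numbers are independent and uniform in $\{1,\dots,W\}$. Define
\[
B=Q^2A+Q(E_1+E_2)+I .
\]
We use four elementary properties.
\begin{itemize}
\item $B\equiv I\pmod Q$. So each leading principal minor $\Delta_j$ of $B$ is $1$ modulo $Q$, and in particular nonzero.
\item Each row and column of $B$ has absolute sum at most $Q^3$. So every minor has magnitude at most $Q^{3n}$.
\item By fast polynomial multiplication for $E_1$, multiplying $B$ or $B^\top$ by a vector of $O(\tau)$-bit integers takes $\Otil(N\tau)$ bit operations.
\item $B/Q^2=A+F$, where $\|F\|_2\le3nW/Q\le\eps/(70nK^2)$.
\end{itemize}
The last property gives $\|A^{-1}F\|_2\le\eps/(70n)$ and $\|(A+F)^{-1}\|_2\le2K$. It follows that
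\begin{equation}\label{eq:pert}
\Big|\frac{\Delta_n}{Q^{2n}\det A}-1\Big|\le\frac\eps2,\qquad
\|Q^2B^{-1}-A^{-1}\|_2\le\frac\eps2,\qquad\|B^{-1}\|_2<\frac12 .
\end{equation}

\subsection{The Last Two Minors Are Coprime}

\begin{lemma}\label{lem:coprime}
With probability at least $1/2$, $\gcd(\Delta_{n-1},\Delta_n)=1$.
\end{lemma}

\begin{proof}
Suppose a prime $p$ divides both minors. Then $p\nmid Q$, so $p\ge11$.

We first claim that the first $n-1$ rows or the first $n-1$ columns of $B$ are dependent modulo $p$. Suppose the rows are independent. Their common kernel is then a line. Since $p\mid\Delta_{n-1}$, this line is spanned by a vector $v$ with $v(n)=0$. Since $p\mid\Delta_n$, the kernel of $B$ is nonzero, so it equals this line. Thus $Bv=0$, and the first $n-1$ columns are dependent.

The matrix $B^\top$ has the same form as $B$, with $A^\top$ in place of $A$. So it suffices to bound by $1/4$ the probability that the first $n-1$ columns are dependent modulo some prime $p\nmid Q$. Each random entry takes any given residue modulo $p$ with probability at most $1/p+1/W$.

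\paragraph{Case 1: $p\le W/(2n)$.}
Fix $E_2$ and a nonzero $v\in\F_p^n$ with $v(n)=0$. Let $j$ be the first index with $v(j)\ne0$. Coordinate $i$ of $Bv$ involves $\xi_{i-j}$ with the nonzero coefficient $Qv(j)$, and otherwise only variables $\xi_m$ with $m<i-j$. Revealing the $\xi_m$ in increasing order gives
\[
\Pr[Bv=0]\le(1/p+1/W)^n\le e^{1/2}p^{-n}.
\]
Up to scaling there are at most $p^{n-1}/(p-1)$ choices of $v$. These primes therefore contribute at most
\[
\sum_{p\ge11}\frac{e^{1/2}}{p(p-1)}\le\frac{e^{1/2}}{10}<\frac16 .
\]

\paragraph{Case 2: $p>W/(2n)$.}
Let $B_{i,j}$ denote the top-left $i\times j$ block of $B$. Take the least $j\le n-1$ for which $B_{j+1,j}$ has dependent columns modulo $p$. Then $p\mid\Delta_j$. By minimality, $B_{j,j-1}$ has independent columns. So the kernel of $B_{j,j}$ modulo $p$ is spanned by one vector $v$, and $v(j)\neq0$. The last row of $B_{j+1,j}$ must annihilate $v$. This determines $E_2(j+1,j)$ modulo $p$ from the other random entries.

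Now fix $j$ and condition on all random entries except $E_2(j+1,j)$. The nonzero integer $\Delta_j$ is then fixed, and it has at most $3n\log_2Q$ prime factors. Each prime factor $p>W/(2n)$ causes the event above with probability at most $(2n+1)/W$. Summing over $j$ and using $\log_2Q\le13Y$, these primes contribute at most
\[
\frac{9n^3\log_2Q}{W}\le\frac{117}{Y^6}<\frac1{12}.\qedhere
\]
\end{proof}

\subsection{The Algorithm and Its Runtime}

We use fast rational reconstruction \cite{WP03} in the following form. Suppose a fraction has numerator and denominator of magnitude at most $H$, and its denominator is coprime to a modulus $m>2H^2$. Then it can be recovered from its residue modulo $m$ in $\Otil(\log m)$ bit operations. The next lemma is the lifting argument of \cite{Kel26}, which we repeat because $B$ is not sparse.

\begin{lemma}\label{lem:lift}
The last column and last row of $B^{-1}$ can be computed exactly in $\Otil(nN\tau)$ bit operations.
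\end{lemma}

\begin{proof}
Start from $b_0=e_n$. For $0\le i<L=6n+1$, let $x_i=b_i\bmod Q$, with entries in $[0,Q)$, and let $b_{i+1}=(b_i-Bx_i)/Q$. The division is exact because $B\equiv I\pmod Q$. By induction $\|b_i\|_\infty\le Q^3$, so each step costs $\Otil(N\tau)$. Telescoping gives
\[
B\sum_{i<L}Q^ix_i\equiv e_n\pmod{Q^L}.
\]
By Cramer's rule, each coordinate of $B^{-1}e_n$ is a minor of $B$, up to sign, divided by $\Delta_n$. Moreover $\gcd(\Delta_n,Q)=1$ and $Q^L>2Q^{6n}$. So fast radix conversion and rational reconstruction recover each coordinate in $\Otil(n\tau)$ bit operations. The same procedure for $B^\top$ gives the last row.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Sample $\Theta(\log n)$ independent matrices $B$ and apply Lemma~\ref{lem:lift} to each. Keep the one for which $B^{-1}(n,n)=\Delta_{n-1}/\Delta_n$ has the largest denominator in lowest terms.

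That denominator is $|\Delta_n|$ if the minors are coprime, and at most $|\Delta_n|/2$ otherwise. By \eqref{eq:pert}, the values $|\Delta_n|$ of different samples differ by a factor less than $2$. So the sample we keep has coprime minors whenever any sample does, which happens with high probability by Lemma~\ref{lem:coprime}. The congruence $\Delta_n\equiv1\pmod Q$ fixes the sign of $\Delta_n$. We output $\Delta_n/Q^{2n}$, which is accurate by \eqref{eq:pert}.

Let $C=\Delta_nB^{-1}$ be the adjugate of $B$. We know its last row and column, and $C(n,n)=\Delta_{n-1}$. By Jacobi's identity, every $2\times2$ minor of $C$ is divisible by $\Delta_n$. Since $\Delta_{n-1}$ is invertible modulo $\Delta_n$,
\[
C(i,j)\equiv C(i,n)\,C(n,j)\,\Delta_{n-1}^{-1}\pmod{\Delta_n}.
\]
By \eqref{eq:pert}, $|C(i,j)|<|\Delta_n|/2$, so this residue determines $C(i,j)$. A query returns $Q^2C(i,j)/\Delta_n$, rounded to within $\eps/2$. This takes a constant number of arithmetic operations on integers of $O(n\tau)$ bits, and it is accurate by \eqref{eq:pert}.
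\end{proof}

\subsection{Singular Laplacians}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Let $\calL=\calL_j$ have order $n$ and nullity $\beta$, and put $Z=\lceil100nK^2/\eps\rceil$. Apply Theorem~\ref{thm:alg} with accuracy $\eps/(10Z)$ to $A_i=Z\calL+iI$ for $i=1,2$. We have $\|A_i^{-1}\|_2\le1$ and $\|A_i\|_{\max}\le ZN+2$, and products with $A_i$ are computed through the boundary operators.

Multiplying eigenvalues gives
\[
\det A_i=i^\beta Z^{n-\beta}\pdet(\calL)\,\pi_i,\qquad\text{where}\quad1\le\pi_i\le e^{2nK/Z}\le1+\eps/10.
\]
The ratio of the two determinants reveals $\beta$, and then $\det A_1$ gives $\pdet\calL$.

The matrix $Z(2A_2^{-1}-A_1^{-1})$ vanishes on $\ker\calL$. On an eigenvector with eigenvalue $\lambda\ge1/K$, it acts as multiplication by $\lambda/\big((\lambda+1/Z)(\lambda+2/Z)\big)$. This is within $3K^2/Z\le\eps/30$ of $1/\lambda$. So the two data structures give each entry of $\calL^\dagger$ within $\pm\eps$.
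\end{proof}

\appendix

\section{Reducing Cycle Detection and Satisfiability to Trace Detection}\label{app}

We prove Lemma~\ref{lem:start}. Suppose that Trace Detection can be solved in time $N^{2-\delta}k^{O(1)}$, where we may take $\delta<1$.

\subsection{Cycle Detection}

We use color coding \cite{AYZ95}. Color the vertices of a directed graph with $m$ edges uniformly at random by $\Z/k\Z$, and keep only the edges from color $i$ to color $i+1$. Split each vertex of color $0$ into a source, which keeps its out-edges, and a sink, which keeps its in-edges. This gives a layered graph of size $O(m)$.

A path from $s_u$ to $t_u$ is a $k$-cycle of the original graph, and a fixed $k$-cycle becomes such a path with probability at least $k^{-k}$. For every fixed $k$, repetition detects $k$-cycles in time $O(m^{2-\delta})$. This refutes Hypothesis~\ref{hyp:cycle}.

\subsection{Branching Programs}

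The construction uses the convexity argument of Behrend and of Ruzsa and Szemer\'edi \cite{Beh46,RS78}, with one coordinate updated at a time as in Hesse's graphs \cite{Hes03}. Sums of squares enforce consistency in a similar way in \cite{ALW14,VC17}.

\paragraph{Reduction Algorithm.}
Take a program with $n$ variables and size $S$, and put $\ell=\lceil12/\delta\rceil$. Add fewer than $2\ell$ unused variables so that $2\ell$ divides $n$, and let $q=2^{n/(2\ell)}$. Split the variables into $\ell$ equal blocks. We view an assignment to one block as a pair $(x,y)\in\{0,\dots,q-1\}^2$. Put $P=Sq$ and $k=(S+1)\ell$.

Each layer consists of the triples $(a,\sigma,h)$, where $a\in(\Z/P\Z)^\ell$, $\sigma$ is a node of the program, and $h\in\{0,\dots,\ell Sq^2\}$. The $k$ steps form passes $i=0,\dots,S$, and each pass visits the blocks $j=1,\dots,\ell$ in order. In step $(i,j)$, the vertex $(a,\sigma,h)$ has the following edges for each $y\in\{0,\dots,q-1\}$.
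\begin{enumerate}
\item If $i<S$, let $x=(a(j)-iy)\bmod P$. If $x<q$, add an edge to $(a+ye_j,\sigma',h+y^2)$ for $\sigma'=\sigma$, and for every arc $\sigma\to\sigma'$ whose literal lies in block $j$ and is true under $(x,y)$.
\item If $i=S$, add an edge to $(a-Sye_j,\sigma,h-Sy^2)$.
\end{enumerate}
We omit duplicate edges and edges for which $h$ leaves its range. In the first layer we keep only the sources $s_a=(a,\text{start},0)$, and in the last only the sinks $t_a=(a,\text{accept},0)$. The size is
\[
N\le q^{\ell+3}S^{O(\ell)}=2^{(1+3/\ell)n/2}S^{O(1)},
\]
and the graph can be built in time $\Otil(N)$.

\paragraph{Relation Between Paths and Assignments.}
Suppose $(x_j,y_j)_{j\le\ell}$ satisfies the program. Start at $s_a$ with $a=(x_1,\dots,x_\ell)$, and choose $y_j$ at every visit to block $j$. In pass $i<S$, coordinate $j$ equals $x_j+iy_j$ when it is visited, so the step reads $(x_j,y_j)$. An accepting path of the program has at most $S$ arcs, and we can follow one arc per pass. The last pass returns $a$ and $h$ to their initial values. So we arrive at $t_a$.

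Conversely, take a path from $s_a$ to $t_a$. Let $y_{i,j}$ be its choice in step $(i,j)$, and put $z_j=y_{S,j}$. Since $a$ returns to its initial value, $\sum_{i<S}y_{i,j}\equiv Sz_j\pmod P$ for each $j$. Both sides lie in $[0,P)$, so they are equal. Since $h$ returns to $0$, we have $\sum_j\sum_{i<S}y_{i,j}^2=S\sum_jz_j^2$. Therefore
\[
\sum_j\sum_{i<S}(y_{i,j}-z_j)^2=S\sum_jz_j^2-2S\sum_jz_j^2+S\sum_jz_j^2=0 .
\]
So $y_{i,j}=z_j$ for all $i$. Coordinate $j$ then equals $a(j)+iz_j$ when it is visited in pass $i$, and every pass $i<S$ reads the same pair $(a(j),z_j)$ for block $j$. The program moves from start to accept along arcs that are true under this one assignment, so it is satisfiable.

\paragraph{Runtime.}
We have $(1+3/\ell)(1-\delta/2)\le1-\delta/4$. Satisfiability is therefore decided in time
\[
N^{2-\delta}k^{O(1)}\le2^{(1-\delta/4)n}S^{O(1)}.
\]
This refutes Hypothesis~\ref{hyp:bp} and completes the proof of Lemma~\ref{lem:start}.\qed

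\end{document}
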